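# Spectral expansion implies topological overlap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a simplicial complex whose links are good enough spectral expanders has Gromov's topological overlap property. In dimension two we find the optimal condition: it suffices that every vertex link has second eigenvalue at most some λ < 1/2. Hence all two-dimensional Ramanujan complexes are topological expanders, as Gromov suggested in 2010, and so are Ramanujan complexes of any dimension and large thickness. We also prove overlap for the finite covers of any 2-complex with Kazhdan fundamental group. The proof in general dimension rests on a pruning lemma. Combined with the reweighting argument of generalized empirical likelihood, this lemma gives the sharp threshold for fractional triangle decompositions of random graphs.

## 1. Introduction

Let $X$ be a finite pure $d$-dimensional simplicial complex with a probability measure $\mu_d$ of full support on its $d$-faces. In all examples $\mu_d$ is uniform. We say $X$ has **overlap at least $c$** if for every continuous $F:X\to\mathbb R^d$ there is a point $y$ with
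$$\mu_d\{\rho: y\in F(\rho)\}\ge c .$$
A family with a common $c>0$ is a family of *topological expanders*. For graphs, a spectral gap implies overlap. We ask whether spectral gaps suffice in higher dimensions. The main test case is that of Ramanujan complexes, which are finite quotients of the buildings of $\mathrm{PGL}_{d+1}$ over local fields.

### Previous results

- Gromov [Gr] proved that coboundary expansion over $\mathbb F_2$ implies overlap; see also [DKW]. He suggested that two-dimensional Ramanujan complexes have the overlap property, and proved it for maps that are at most $k$-to-one with $k$ bounded (see [KKL, §1]).
- Spectral hypotheses give overlap for maps that are *affine on each face* [FGLNP, O2]. They do not give coboundary expansion over $\mathbb F_2$ [GW].
- Kaufman, Kazhdan and Lubotzky [KKL] for $d=2$, and Evra and Kaufman [EK] for all $d$, proved overlap for the *$d$-skeleton of a $(d+1)$-dimensional* Ramanujan complex of large thickness. This method, refined in [DD], needs the extra dimension and needs coboundary expansion of the links. Bounded-degree $\mathbb F_2$-coboundary expanders have recently been constructed in every dimension [OA].
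- Bader and Sauer [BS1] proved that finite covers of a complex with property (T) have integral coboundary expansion in the $\ell^1$ norm, in degrees 0 and 1. They deduced a codimension-two waist inequality. The $\ell^1$ norm counts multiplicities, so it does not bound the number of distinct faces meeting a fibre. See [BS2] for related questions on overlap.

### New results

Write $\|f\|$ for the measure of the support of a cochain $f$. Call $X$ **$h$-expanding over a ring $R$** if for all $0\le k<d$ and $f\in C^k(X;R)$ there is $g\in C^{k-1}(X;R)$ with
$$h\,\|f-\delta g\|\le\|\delta f\| .$$
Cochains are augmented, so the coboundaries in degree 0 are the constants. Local spectral expansion, in its usual one-sided form, is recalled in §2.

**Theorem 1.** For every $d\ge1$ there are $\lambda_d,c_d>0$ such that every $d$-dimensional $\lambda_d$-local spectral expander is $c_d$-expanding over $\mathbb R$ and has overlap at least $c_d$.

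**Theorem 2.** Let $X$ be a connected pure 2-complex whose vertex links have second eigenvalue at most $\lambda$, where $0\le\lambda<1/2$. Then $X$ is $10^{-4}(1-2\lambda)^4$-expanding over $\mathbb Z$ and has overlap at least $10^{-10}(1-2\lambda)^8$.

The threshold $1/2$ is optimal. The standard triangulations of the torus have hexagonal links, with $\lambda=1/2$. Folding each circle factor onto an interval gives a map to the plane that covers every point by at most 24 triangles.

**Corollary 3.**

(a) All two-dimensional Ramanujan complexes, over every residue field, have overlap at least an absolute positive constant.

(b) For every $d$ there is $q_0$ with the following property. Consider the building of a simple group of rank $d$ over a local field whose residue field has size at least $q_0$. Every finite simplicial complex covered by this building has overlap at least $c_d$.

**Theorem 4.** Let $K$ be a finite connected pure 2-complex whose fundamental group has property (T). There is $c>0$ such that every connected finite cover of $K$ is $c$-expanding over $\mathbb Z$ and has overlap at least $c$.

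For $d\ge3$ we do not determine the best $\lambda_d$, and we do not treat small residue fields.

The method has a second application. A *fractional triangle decomposition* of a graph is a nonnegative weighting of its triangles in which every edge receives total weight 1.

**Theorem 5.** Fix $\varepsilon>0$. If $np^2\ge(3/2+\varepsilon)\log n$, then with high probability $G(n,p)$ has a fractional triangle decomposition.

The constant $3/2$ is the threshold for every edge to lie in a triangle. Theorem 5 was conjectured by Mahabaduge and Simkin [MS]. Joos and Smith [JS] proved it for $p\ge n^{-1/2+o(1)}$, and Tran [T] for $np^2\ge C\log n$ with $C$ large.

### Method

Chang, Chen and Chen [CCC] solve a growing number of moment equations by reweighting a dependent sample. Their key step (Lemma 7 there) is that a lower eigenvalue bound for the covariance of the moment vectors survives weights close to 1. The concave dual problem then has a maximizer, and its first-order condition solves the equations exactly.

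We use this scheme in §7, though no theorem of [CCC]. The argument of §4 can be put in a similar form, in which the observations are the faces $\rho$ of a complex, and the moment vector of $\rho$ is its boundary $\partial\rho$. The covariance bound is Garland's inequality [Ga].

The difficulty there is that the weights must vanish on an arbitrary set $B$ of faces. In §3 we discard a further $O(\mu(B))$ fraction of the faces, so that the weights are close to 1 in conditional mean. The dual problem then fills every surviving cycle while avoiding $B$ (§4). This turns an $\ell^2$ bound into a bound on supports, which is what overlap requires (§5). The sharp two-dimensional result needs an additional argument (§6). In §7 a different empirical likelihood criterion produces positive weights.

## 2. Notation

Choose a $d$-face according to $\mu_d$ and order its vertices uniformly at random as $v_0,\dots,v_d$. Let $X(k)$ be the set of $k$-faces, with $X(-1)=\{\emptyset\}$, and let $\mu_k$ be the law of $\{v_0,\dots,v_k\}$. Thus $\|f\|=\mu_k(\operatorname{supp}f)$ for a $k$-cochain $f$.

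Condition on $\{v_0,\dots,v_k\}=\sigma$. For $k\le d-1$, let $\mu_\sigma$ be the law of $v_{k+1}$. For $k\le d-2$, the *link graph* $G_\sigma$ is the law of $(u,v)=(v_{k+1},v_{k+2})$. For $\lambda\ge0$, its random walk has second eigenvalue at most $\lambda$ exactly when
$$\mathbb E\,\varphi(u)\varphi(v)\le(\mathbb E\varphi)^2+\lambda\operatorname{Var}\varphi\qquad\text{for all real }\varphi. \tag{1}$$
The complex is a **$\lambda$-local spectral expander** if (1) holds for every $\sigma$ of dimension at most $d-2$, including $\emptyset$. The $m$-skeleton, weighted by $\mu_m$, inherits this property.

For sets $S,T$ of link vertices, (1) gives
$$\mathbb P(u\in T,\ v\in S)\le2\mu_\sigma(T)\mu_\sigma(S)+\lambda\big(\mu_\sigma(T)+\mu_\sigma(S)\big). \tag{2}$$
Indeed, for nonempty $S,T$ take $\varphi=a1_T+a^{-1}1_S$ with $a^2=\mu_\sigma(S)/\mu_\sigma(T)$. The left side of (1) is at least $2\mathbb P(u\in T,v\in S)$. Also $(\mathbb E\varphi)^2=4\mu_\sigma(T)\mu_\sigma(S)$ and $\mathbb E\varphi^2\le2\mu_\sigma(T)+2\mu_\sigma(S)$.

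We will use Oppenheim's *trickling-down theorem* [O1]. Suppose all link graphs are connected, and those of the $(d-2)$-faces have second eigenvalue at most $\gamma\in[0,1/d)$. Then $X$ is a $\gamma/(1-(d-1)\gamma)$-local spectral expander.

## 3. Pruning

The next lemma extends expander pruning for graphs (see [SW]) to complexes. The hierarchy of thresholds is modelled on the fat faces of [KKL, EK].

**Lemma 6.** For $m\ge1$ and $0<\eta<1$ there is $K=K(m,\eta)\ge1/\eta$ with the following property. Let $X$ be an $m$-dimensional $\lambda$-local spectral expander with $\lambda\le1/K$, and let $B\subseteq X(m)$. Then there is a subcomplex $Y$, possibly with no faces, such that:

1. $Y\cap B=\emptyset$;
2. $\mu_k(X(k)\setminus Y)\le K\mu_m(B)$ for all $k$;
3. every $\tau\in Y(m-1)$ satisfies $\mu_\tau\{v:\tau\cup v\notin Y\}\le\eta$.

*Proof.* Put $\eta_{m-1}=\eta$ and $\eta_{k-1}=\eta_k/(4m)$ for $0\le k\le m-1$. Start with $W=B$. For $-1\le k<m$, call a $k$-face $\tau\notin W$ *heavy* if
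$$\mu_\tau\{v:\tau\cup v\in W\}>\eta_k .$$
While a heavy face exists, select one **of smallest dimension**, and add it and all faces containing it to $W$.

The set $W$ is always closed upwards. Let $Y$ be the complement of its final value. Properties 1 and 3 hold by construction.

Let $D_k$ be the set of selected $k$-faces, with $D_m=B$. Put $a_k=\mu_k(D_k)$ and $w=\mu_m(X(m)\setminus Y)$. Upward closure gives $a_k\le\mu_k(X(k)\setminus Y)\le w$ for all $k$. Every removed $m$-face contains a member of some $D_k$, so
$$w\le\sum_k\binom{m+1}{k+1}a_k\le2^{m+1}\max_k a_k. \tag{3}$$

Fix $k<m$. For $\tau\in D_k$, let $W_\tau$ be the value of $W$ just before $\tau$ is selected. If $\tau\sim\mu_k$ and $v\sim\mu_\tau$, then
$$\eta_ka_k\le\mathbb P(\tau\in D_k,\ \tau\cup v\in W_\tau).$$
On this event there are two possibilities. The first is $\tau\cup v\in D_{k+1}$, which has probability at most $a_{k+1}$.

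The second is that $\tau\cup v$ properly contains a previously selected face. That face is not contained in $\tau$, so it contains $v$ and omits some $u\in\tau$. Hence $(\tau\setminus u)\cup v\in W_\tau$. This is impossible for $k=-1$. For $k\ge0$, a union bound over $u$ shows that its probability is at most
$$(k+1)\,\mathbb P\big(\sigma\cup u\in D_k,\ \sigma\cup v\in W_{\sigma\cup u}\big),\qquad\sigma\sim\mu_{k-1},\ (u,v)\sim G_\sigma. \tag{4}$$

Fix $\sigma$ and let $T_\sigma=\{u:\sigma\cup u\in D_k\}$. If $T_\sigma$ is empty, put $S_\sigma=\emptyset$. Otherwise let $\tau^*$ be the last selected face of the form $\sigma\cup u$, and put
$$S_\sigma=\{v:\sigma\cup v\in W_{\tau^*}\}.$$
When $\tau^*$ was selected, $\sigma$ was not in $W$. It was not heavy either, since it has smaller dimension than $\tau^*$. Therefore $\mu_\sigma(S_\sigma)\le\eta_{k-1}$.

The event in (4) implies $u\in T_\sigma$ and $v\in S_\sigma$. Moreover $\mathbb E\mu_\sigma(T_\sigma)=a_k\le w$ and $\mathbb E\mu_\sigma(S_\sigma)\le w$. By (2), the quantity (4) is at most
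$$m(2\eta_{k-1}a_k+2\lambda w)=\tfrac12\eta_ka_k+2m\lambda w.$$

Put $A=2/\eta_{-1}$. We have shown that $a_k\le A(a_{k+1}+2m\lambda w)$ for $-1\le k<m$. Iterating and using (3),
$$w\le K_0\big(\mu_m(B)+2m\lambda w\big),\qquad K_0=(2A+2)^{m+1}.$$
Take $K=4mK_0$. Then $\lambda\le1/K$ gives $w\le2K_0\mu_m(B)$, which proves property 2. ∎

Let $\omega$ be the indicator of $Y(m)$. This weight barely changes covariances. Fix $\sigma\in X(m-2)$, let $(u,v)\sim G_\sigma$, and evaluate $\omega$ at $\sigma\cup\{u,v\}$. Suppose $\varphi(u)=0$ whenever $\sigma\cup u\notin Y$. Symmetry and property 3 give
$$\big|\mathbb E(1-\omega)\varphi(u)\varphi(v)\big|\le\mathbb E(1-\omega)\varphi(u)^2\le\eta\,\mathbb E\varphi^2. \tag{5}$$

## 4. Reweighting and real coboundary expansion

**Proposition 7.** Let $K_d=\max_{1\le m\le d}K(m,1/(6m))$. Every $d$-dimensional $\lambda$-local spectral expander with $\lambda\le1/K_d$ is $(1/K_d)$-expanding over $\mathbb R$.

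*Proof.* Let $f\in C^k(X;\mathbb R)$ with $0\le k<d$. Put $m=k+1$ and $\eta=1/(6m)$, so that $\lambda\le\eta$. Apply Lemma 6 to the $m$-skeleton with $B=\operatorname{supp}\delta f$. If $Y(k)$ is empty, then $K_d\|\delta f\|\ge1$ and we may take $g=0$. Assume it is nonempty.

*The covariance bound.* Give $C^k(Y;\mathbb R)$ the inner product with weights $\mu_k$, and extend its elements by zero to $X$. Let $x\in C^k(Y;\mathbb R)$ be orthogonal to the coboundaries of $Y$.

For an ordered $(k-1)$-face $\sigma$, the function $u\mapsto x(\sigma u)$ has mean zero under $\mu_\sigma$. For $\sigma\in Y$, this is orthogonality to the coboundary of the elementary cochain at $\sigma$. For $\sigma\notin Y$, the function vanishes.

Write the random ordered $m$-face as $(\sigma,u,v)$. Expanding the square and using exchangeability, then (1) and (5), we get
$$
\begin{aligned}
\mathbb E\,\omega(\delta x)^2&=(m+1)\,\mathbb E\,\omega\,x(\sigma u)^2-(m+1)m\,\mathbb E\,\omega\,x(\sigma u)x(\sigma v)\\
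&\ge(m+1)\big[1-\eta-m(\lambda+\eta)\big]\mathbb Ex^2\ \ge\ \mathbb Ex^2 .
\end{aligned}\tag{6}
$$

*The dual problem.* Let $z$ be a reduced $k$-cycle of $Y$. Consider the quadratic empirical likelihood criterion
$$x\longmapsto x(z)-\tfrac12\,\mathbb E\,\omega(\delta x)^2,\qquad x\in C^k(Y;\mathbb R).$$
It is unchanged by adding coboundaries. By (6), it tends to $-\infty$ on their orthogonal complement. So it has a maximizer $\hat x$, and the first-order condition reads
$$z=\sum_{\rho\in Y(m)}\mu_m(\rho)\,\delta\hat x(\rho)\;\partial\rho .$$

Since $\delta f$ vanishes on $Y(m)$, it follows that $f(z)=0$. This holds for every $z$, so $f|_Y=\delta g$ for some $g\in C^{k-1}(Y;\mathbb R)$. Extend $g$ by zero. Then $f-\delta g$ vanishes on $Y(k)$, and property 2 gives $\|f-\delta g\|\le K_d\|\delta f\|$. ∎

## 5. From coboundary expansion to overlap

The following is Gromov's filling argument [Gr, DKW]. We give the proof because we need it in characteristic zero.

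**Proposition 8.** If $X$ is $h$-expanding over $R=\mathbb R$ or $R=\mathbb Z$, with $h>0$, then $X$ has overlap at least $(1+3^d/h)^{-d}$.

*Proof.* Let $F:X\to\mathbb R^d$ be continuous, and put $c=\max_y\mu_d\{\rho:y\in F(\rho)\}$. Take a closed cube $Q\supseteq F(X)$.

Each $y\in Q$ has a neighbourhood meeting only those sets $F(\rho)$ that contain $y$. Let $r$ be a Lebesgue number of this cover. If a set meets $F(\tau)$, it meets $F(\rho)$ for every $\rho\supseteq\tau$. Hence every $U\subseteq Q$ of diameter less than $r$ satisfies
$$\mu_k\{\tau:F(\tau)\cap U\ne\emptyset\}\le c\qquad(0\le k\le d). \tag{7}$$

Subdivide $Q$ into grid cubes of diameter $r'<r/3$, and triangulate this grid without new vertices. Call the result $T$. Every simplex of $T$ is a facet of at most $3^d$ simplices.

Let $F'$ be a simplicial approximation to $F$, from a subdivision of $X$ to $T$. It satisfies $|F-F'|\le r'$. Together with the subdivision operator it induces a cochain map
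$$\Phi:C^*(T;R)\to C^*(X;R),\qquad\Phi(1)=1.$$
Orient the simplices $s$ of $T$, and let $s^*$ be the corresponding basis cochains. If $\Phi(s^*)(\tau)\neq0$, then $F(\tau)$ comes within distance $r'$ of $s$. So (7) gives $\|\Phi(s^*)\|\le c$.

For $j=d,d-1,\dots,1$ we construct linear maps $H:C^j(T;R)\to C^{j-1}(X;R)$ with $\delta H+H\delta=\Phi$. Start with $H=0$ on $C^{d+1}(T;R)=0$. Suppose $H$ has been constructed in degrees above $j$, where $j\ge0$. For each $j$-simplex $s$ put
$$z_s=\Phi(s^*)-H(\delta s^*),\qquad b_j=\max_s\|z_s\|.$$

Each $z_s$ is a coboundary. For $j=d$, this holds because $H^d(Q;R)=0$, so $s^*$ is a coboundary. For $j<d$ we have
$$\delta z_s=(\Phi-\delta H)(\delta s^*)=H(\delta\delta s^*)=0,$$
and expansion implies that every cocycle of degree less than $d$ is a coboundary.

If $j\ge1$, expansion lets us choose $H(s^*)$ with $\delta H(s^*)=z_s$ and $\|H(s^*)\|\le b_j/h$. This completes the inductive step.

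We have $b_d\le c$ and $b_j\le c+3^db_{j+1}/h$. Therefore $b_0\le c(1+3^d/h)^d$.

For each vertex $s$ of $T$, the cochain $z_s$ is constant, and
$$\sum_s z_s=\Phi(1)-H(\delta1)=1 .$$
So some $z_s$ is a nonzero constant, and $b_0=1$. ∎

Propositions 7 and 8 prove **Theorem 1**.

*Proof of Corollary 3(b).* The complex and all its link graphs are connected. Let $q$ be the size of the residue field. The links of $(d-2)$-faces are finite generalized polygons of orders $s,t\ge q$. Their nontrivial adjacency eigenvalues have modulus at most $\sqrt s+\sqrt t$ [FH]. After dividing by $\sqrt{(s+1)(t+1)}$, their second eigenvalue is at most $2/\sqrt q$. For large $q$, apply trickling down and Theorem 1. ∎

## 6. Dimension two

Near $\lambda=1/2$ we cannot afford to prune. Instead we tilt the random walk by the complex weights $e^{itf}$ and follow the minimal energy as $t$ varies. As in the localization argument of [CCC], an estimate valid in a small region forces the optimum well inside that region.

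### 6.1 A proposition about graphs

Consider a finite multigraph with vertex set $V$, loops allowed. Let $e=(u\to v)$ be a random oriented edge whose law is invariant under reversal. Give $V$ the law of $u$, assumed to have full support. Let $f$ be an integer function on oriented edges that changes sign under reversal.

For $t\in\mathbb R$ and $\varphi:V\to\mathbb C$ define
$$M_t\varphi(u)=\mathbb E\big[e^{itf(e)}\varphi(v)\mid u\big],\qquad L_t=I-M_t,$$
$$Q_t(\varphi)=\langle L_t\varphi,\varphi\rangle=\tfrac12\mathbb E\big|\varphi(u)-e^{itf(e)}\varphi(v)\big|^2 .$$
The operator $M_t$ is self-adjoint and does not increase the supremum norm. Also $0\le L_t\le2$.

**Proposition 9.** Let $0<\kappa\le1$ and $b\ge0$. Suppose that for all $t$ and $\varphi$,
$$Q_0(\varphi)\ge\kappa\operatorname{Var}\varphi, \tag{8}$$
$$\|L_t\varphi\|_2^2\ge\kappa\,Q_t(\varphi)-b\,\|\varphi\|_\infty^2. \tag{9}$$
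Then there is $g:V\to\mathbb Z$ with $\mathbb P\big(f(e)\ne g(v)-g(u)\big)\le2400\,b/\kappa^4$.

*Proof.* Put $\epsilon=48b/\kappa^2$ and $s=\log(48/\kappa)/(2\kappa)$. Then $4s\le8/\kappa^2$. We may assume $2400b<\kappa^4$, and this gives $\epsilon<1/(4s)$.

**Step 1: every tilt has small energy.** Let $\mathcal E(t)$ be the minimum of $Q_t(\varphi)$ over functions with $|\varphi|\equiv1$. We claim that
$$\mathcal E(t)\le1/(4s)\quad\Longrightarrow\quad\mathcal E(t)\le\epsilon. \tag{10}$$

Fix $t$ satisfying the hypothesis and a minimizer $\varphi$. Write $\mathcal E=\mathcal E(t)$. For $x\ge0$ put $\varphi_x=e^{-xL_t}\varphi=e^{-x}e^{xM_t}\varphi$, so that $|\varphi_x|\le1$. Let $q(x)=Q_t(\varphi_x)$. By (9),
$$q'(x)=-2\|L_t\varphi_x\|_2^2\le-2\kappa q(x)+2b .$$
Thus $q$ is nonincreasing and $q(s)\le\kappa\mathcal E/48+b/\kappa$.

The derivative of $\|\varphi_x\|_2^2$ is $-2q(x)\ge-2\mathcal E$. Hence
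$$a:=\mathbb E|\varphi_s|\ge\|\varphi_s\|_2^2\ge1-2s\mathcal E\ge\tfrac12 .$$
Write $\varphi_s=|\varphi_s|\psi$ with $|\psi|\equiv1$. The triangle inequality gives $Q_0(|\varphi_s|)\le q(s)$. So by (8),
$$\|\varphi_s-a\psi\|_2^2=\operatorname{Var}|\varphi_s|\le q(s)/\kappa .$$
Consequently $Q_t(a\psi)\le2q(s)+4q(s)/\kappa\le6q(s)/\kappa$, and
$$\mathcal E\le Q_t(\psi)\le24q(s)/\kappa\le\mathcal E/2+24b/\kappa^2 .$$
This proves (10).

The function $\mathcal E(t)$ is continuous and vanishes at $0$. By (10) it takes no value in $(\epsilon,1/(4s)]$. Therefore $\mathcal E(t)\le\epsilon$ for every $t$.

**Step 2: decoding.** We use the Fourier analysis of the linearity test [BCHKS]. Choose an integer $N>|V|\max|f|$. Let $t,t'$ be independent and uniform in the cyclic group $(2\pi/N)\mathbb Z/2\pi\mathbb Z$. For each $t$ in this group choose $\psi_t$ with $|\psi_t|\equiv1$ and $Q_t(\psi_t)\le\epsilon$.

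In the product $\xi=\psi_t\psi_{t'}\overline{\psi_{t+t'}}$ the three tilts cancel. The triangle inequality therefore gives $Q_0(\xi)\le9\epsilon$. By (8), $|\mathbb E_u\xi(u)|^2\ge1-9\epsilon/\kappa$.

For vertices $u,r$ put $h_{u,r}(t)=\psi_t(u)\overline{\psi_t(r)}$. Averaging over independent $u$ and $r$,
$$\mathbb E_{u,r}\,\mathbb E_{t,t'}\,h_{u,r}(t)h_{u,r}(t')\overline{h_{u,r}(t+t')}=\mathbb E_{t,t'}|\mathbb E_u\xi(u)|^2\ge1-9\epsilon/\kappa .$$
Fix $r$ for which the real part of the average over $u,t,t'$ is at least $1-9\epsilon/\kappa$. Write $h_u=h_{u,r}$ and expand
$$h_u(t)=\sum_{n\in\mathbb Z/N}\hat h_u(n)e^{-int}.$$
For each $u$, the average over $t,t'$ above equals $\sum_n|\hat h_u(n)|^2\hat h_u(n)$, and $\sum_n|\hat h_u(n)|^2=1$.

Let $g_0(u)\in\mathbb Z/N$ maximize $\operatorname{Re}\hat h_u(n)$. Then $\mathbb E_u\operatorname{Re}\hat h_u(g_0(u))\ge1-9\epsilon/\kappa$. Equivalently,
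$$\mathbb E_{u,t}\big|h_u(t)-e^{-itg_0(u)}\big|^2\le18\epsilon/\kappa .$$
We also have $\mathbb E_{e,t}|h_u(t)-e^{itf(e)}h_v(t)|^2\le2\epsilon$.

Let $P$ be the probability that $f(e)\not\equiv g_0(v)-g_0(u)\pmod N$. Distinct characters are at $L^2$ distance $\sqrt2$, so
$$\sqrt{2P}\le\sqrt{2\epsilon}+2\sqrt{18\epsilon/\kappa}.$$
Thus $P\le49\epsilon/\kappa\le2400b/\kappa^4$.

Finally, consider the subgraph on which the congruence holds. The sum of $f$ around any simple cycle in it is divisible by $N$ and has modulus less than $N$, so it is zero. Hence $f$ is the coboundary of an integer function $g$ on this subgraph. ∎

Inequality (8) also gives expansion in degree 0. If the level sets of $g:V\to\mathbb Z$ have measures $p_i$, then applying (8) to their indicators gives
$$\mathbb P\big(g(u)\ne g(v)\big)\ge\kappa\sum_ip_i(1-p_i)\ge\kappa\,(1-\max_ip_i). \tag{11}$$

### 6.2 Proof of Theorem 2 and Corollary 3(a)

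We verify (9) on the 1-skeleton by a twisted form of the computation of Żuk [Z] and Oppenheim [O1]. Let $f\in C^1(X;\mathbb Z)$, and let $(w,u,v)$ be the random ordered triangle.

On the link of $w$ put $\varphi^w(u)=e^{itf(w,u)}\varphi(u)$. Its mean is $M_t\varphi(w)$. Apply (1) to its real and imaginary parts and average over $w$:
$$\tfrac12\mathbb E|\varphi^w(u)-\varphi^w(v)|^2\ge(1-\lambda)\big(\|\varphi\|_2^2-\|M_t\varphi\|_2^2\big)=(1-\lambda)\big(2Q_t(\varphi)-\|L_t\varphi\|_2^2\big).$$
If $\delta f(w,u,v)=0$, then $|\varphi^w(u)-\varphi^w(v)|=|\varphi(u)-e^{itf(u,v)}\varphi(v)|$. So the left side is at most $Q_t(\varphi)+2\|\delta f\|\,\|\varphi\|_\infty^2$. Rearranging gives (9) with
$$\kappa=\frac{1-2\lambda}{1-\lambda}\ge1-2\lambda,\qquad b=4\|\delta f\| .$$

Taking $f=0$ gives $L_0^2\ge\kappa L_0$. Since $X$ is connected, (8) follows. By Proposition 9 and (11), $X$ is $10^{-4}\kappa^4$-expanding over $\mathbb Z$. Proposition 8 then gives overlap at least $10^{-10}\kappa^8$. This proves Theorem 2.

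The vertex links of a two-dimensional Ramanujan complex are incidence graphs of projective planes of some order $q\ge2$. Their second eigenvalue is $\sqrt q/(q+1)\le\sqrt2/3<1/2$. This proves Corollary 3(a). ∎

### 6.3 Proof of Theorem 4

We use Ozawa's theorem [Oz]. Let $\nu$ be a finitely supported symmetric probability measure generating a group $\Gamma$ with property (T), and let $\Delta=1-\sum_\gamma\nu(\gamma)\gamma$. Then
$$\Delta^2-\kappa\Delta=\sum_i\xi_i^*\xi_i \tag{12}$$
for some $\kappa>0$ and finitely many $\xi_i\in\mathbb R[\Gamma]$.

Fix a spanning tree of $K$. Let $S$ be the set of oriented edges outside it, and let $\mathsf F$ be the free group they generate, with reversal as inversion. Then $\Gamma=\pi_1(K)$ is the quotient of $\mathsf F$ by one relator for each triangle. Let $\nu$ be the image of the uniform measure on $S$.

Let $X$ be a connected finite cover. All implied constants below are independent of $X$. The measures $\mu_k$ on $X$ are within constant factors of uniform. Let $V$ be the set of lifts of the tree. Contracting these lifts gives a connected multigraph on $V$, with an edge $u\to ua$ for each $u\in V$ and $a\in S$. Give its edges the uniform measure.

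Let $f\in C^1(X;\mathbb Z)$. After subtracting a coboundary, we may assume $f$ vanishes on the lifts of the tree. For $x\in\mathsf F$, let $f(u,x)$ be the sum of $f$ along the path from $u$ spelled by $x$. Then
$$\pi_t(x)\varphi(u)=e^{itf(u,x)}\varphi(ux)$$
defines a unitary representation of $\mathsf F$ that preserves the supremum norm. We have $L_t=\pi_t(\tilde\Delta)$, where $\tilde\Delta=1-|S|^{-1}\sum_{a\in S}a$.

Suppose $x$ is trivial in $\Gamma$, and write it as a fixed product of conjugates of relators and their inverses. Then $ux=u$, and $f(u,x)$ is a sum of values $\pm\delta f(\rho)$, one for each factor. As $u$ runs over $V$, each of these triangles $\rho$ runs once over the lifts of a fixed triangle of $K$. So $f(u,x)=0$ outside an $O_x(\|\delta f\|)$ fraction of $V$.

If $x,y\in\mathsf F$ have the same image in $\Gamma$, apply this to $xy^{-1}$. It gives
$$\big|\langle(\pi_t(x)-\pi_t(y))\varphi,\varphi\rangle\big|\le O_{x,y}(\|\delta f\|)\,\|\varphi\|_\infty^2 .$$

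Lift the $\xi_i$ to $\mathbb R[\mathsf F]$. Identity (12) then holds for $\tilde\Delta$, up to a fixed finite linear combination of such differences $x-y$. Applying $\pi_t$ gives (9) with $b=O(\|\delta f\|)$. We may decrease $\kappa$ to be at most 1. The case $f=0$ gives (8).

Proposition 9 now provides $g:V\to\mathbb Z$. Viewed as a cochain constant on each lift of the tree, it satisfies $\|f-\delta g\|=O(\|\delta f\|)$.

In degree 0, a function $g$ is nonconstant on only an $O(\|\delta g\|)$ fraction of the lifts of the tree. Make it constant on these. This changes $g$ and $\delta g$ on sets of measure $O(\|\delta g\|)$. Applying (11) on $V$ shows that $g$ is within $O(\|\delta g\|)$ of a constant.

So the covers are uniformly expanding over $\mathbb Z$, and Proposition 8 completes the proof. ∎

## 7. Positive weights and fractional decompositions

The quadratic criterion of §4 gives signed weights. A criterion with bounded positive slope gives positive ones.

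**Proposition 10.** There are absolute constants $\lambda_*,\theta>0$ with the following property. Let $X$ be a connected pure 2-complex with uniform $\mu_2$. Suppose its vertex links are connected and have all nontrivial eigenvalues in $[-\lambda_*,\lambda_*]$. Suppose also that, for some $D$, every edge lies in $(1\pm\theta)D$ triangles. Then the triangles have positive weights that sum to 1 on every edge.

*Proof.* Put $\eta=1/12$, $K=K(2,\eta)$, $\lambda_*=1/(2K)$ and $\theta=1/(20(K+1))$. By trickling down, Lemma 6 applies to $X$.

For a real function $x$ on unoriented edges, let $Sx(\rho)$ be its sum over the three edges of $\rho$. Fix $t>0$ and prune with $B=\{|Sx|>t\}$. Put $y=x1_{Y(1)}$. By (5) and the lower eigenvalue bound,
$$\mathbb E\,\omega(Sy)^2=3\,\mathbb E\,\omega\,y(wu)^2+6\,\mathbb E\,\omega\,y(wu)y(wv)\ge\big[3(1-\eta)-6(\lambda_*+\eta)\big]\mathbb Ey^2\ge\mathbb Ey^2 .$$
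On $Y(2)$ we have $Sy=Sx$ and $|Sx|\le t$. Property 2 and Chebyshev's inequality give
$$\mathbb P(|x|>t)\le K\,\mathbb P(|Sx|>t)+t^{-2}\,\mathbb E\big[(Sx)^21_{\{|Sx|\le t\}}\big].$$
Integrating over $t>0$ yields
$$\mathbb E|x|\le(K+1)\,\mathbb E|Sx|. \tag{13}$$

Take the concave function $\ell(v)=v-\frac12\sqrt{1+v^2}$, whose derivative lies in $(\frac12,\frac32)$. Let $\bar x$ be the unweighted average of $x$. The degree hypothesis gives $|\mathbb Ex-\bar x|\le3\theta\,\mathbb E|x|$. Since $\mathbb E\,Sx=3\,\mathbb Ex$,
$$J(x):=\mathbb E\,\ell(Sx)-3\bar x\le9\theta\,\mathbb E|x|-\tfrac12\mathbb E|Sx| .$$
By (13), $J(x)\to-\infty$ as $x\to\infty$. So $J$ has a maximizer $\hat x$. Its first-order condition says that for every edge $e$,
$$\sum_{\rho\supset e}\ell'(S\hat x(\rho))=3|X(2)|/|X(1)| .$$
Rescaling these positive weights finishes the proof. ∎

*Proof of Theorem 5.* Let $G=G(n,p)$ and $D=np^2$. All assertions about $G$ hold with high probability. In particular, $G$ is connected.

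*Links.* We use the following consequence of [HKP, Theorem 1.1] and the standard connectivity estimate. Fix $\gamma>0$. If $Np\ge(3+\varepsilon)\log N$, then with probability $1-o(N^{-2})$ the graph $G(N,p)$ is connected and all nontrivial eigenvalues of its random walk have modulus at most $\gamma$.

Each vertex of $G$ has $N=(1+o(1))np\ge\sqrt n$ neighbours. Conditionally on this set, they span a copy of $G(N,p)$. Since $\log N=\frac12\log(nD)+o(1)$, the hypothesis above holds. So all links are connected and have nontrivial eigenvalues of modulus at most $\lambda_*/2$.

Call an edge *atypical* if its number of triangles is not $(1\pm\theta/2)D$. If $D\ge C\log n$ for a large constant $C$, Chernoff's bound shows that no edge is atypical, and Proposition 10 applies. So assume $D\le C\log n$.

There are now $n^{3/2+o(1)}$ edges in expectation. Since $D\ge(3/2+\varepsilon)\log n$, Chernoff's bound shows that every edge lies in at least $cD$ triangles, for some $c=c(\varepsilon)>0$. Also no three vertices have eight common neighbours, because $n^3(np^3)^8\to0$.

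*Atypical edges are sparse.* Call two edges adjacent if they share a triangle. We claim that, for some constant $L$, no edge has $L$ atypical edges within distance 2.

Otherwise $G$ contains a subgraph $H$ with $L$ atypical edges $e_1,\dots,e_L$, built from one edge by attaching at most $2L$ triangles along existing edges. If $H$ has $k$ vertices, it has at least $2k-3$ edges. The expected number of subgraphs of this form, with $L$ marked edges, is therefore $O_L(n^2pD^{2L})\le n^2$.

Condition on one such $H$ being present. Let $Z_i$ count the vertices outside $H$ whose neighbourhood in $V(H)$ is exactly $e_i$. By the bound on common neighbours of triples, $e_i$ lies in $Z_i+O_L(1)$ triangles. So if all the $e_i$ are atypical, then at least $L/2$ of the $Z_i$ deviate from $D$ by more than $\theta D/4$ in the same direction.

The $Z_i$ are cell counts of a multinomial distribution, so they are negatively associated. Their means are $(1+o(1))D$. By Chernoff's bound, each deviation has probability at most $n^{-\alpha}$, where $\alpha>0$ does not depend on $L$. The joint event thus has probability at most $2^{L+1}n^{-\alpha L/2}$. Taking $L\ge6/\alpha$ proves the claim.

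*Removing atypical edges.* Process the atypical edges in turn. For each one not yet covered, choose a triangle containing it that is edge-disjoint from the earlier choices.

Consider any edge $e$. If a chosen triangle shares an edge with a triangle at $e$, then its atypical edge is within distance 2 of $e$. Two distinct edges lie in at most one common triangle. Hence, at every stage, at most $3L$ triangles at $e$ contain a covered edge other than $e$. Since $cD>3L$, the process succeeds.

Let $G'$ be the graph of uncovered edges. The same count shows that the ends of every covered edge have a common neighbour in $G'$, so $G'$ is connected. It also shows that every edge of $G'$ lies in $(1\pm\theta)D$ triangles of $G'$.

Each link of $G'$ is a subgraph of the corresponding link of $G$, in which every remaining vertex keeps a $1-o(1)$ fraction of its edges. The argument of (5) and the min–max principle bound all its eigenvalues except the largest by $\lambda_*/2+o(1)$ in modulus.

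Proposition 10 now gives a fractional triangle decomposition of $G'$. Giving each chosen triangle weight 1 extends it to $G$. ∎
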